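\documentclass[12pt]{article}
\usepackage[a4paper,margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[ruled,vlined]{algorithm2e}

\newcommand{\Viol}{{\sf V}}
\newcommand{\Exp}{\mathrm{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\Restrict}{\texttt{Restrict}}
\newcommand{\Search}{\texttt{Search}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Exponential Lower Bounds for\\ LP-type Problems and Violator Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}\textbf{Abstract}\end{center}
LP-type problems of combinatorial dimension $d$ can be solved by randomized
algorithms whose dependence on $d$ is subexponential. No deterministic
algorithm with this property is known. For the more general violator spaces,
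no such algorithm is known at all.

We prove the following bounds on the number of primitive operations.
$(a)$~Every deterministic algorithm needs $2^{\Omega(d)}$ operations on
LP-type problems with $O(d)$ constraints. This is optimal up to the constant
in the exponent, and it shows that the subexponential algorithms cannot be
derandomized within the framework.
$(b)$~Every randomized algorithm needs $2^{\Omega(\sqrt d)}$ operations on
nondegenerate violator spaces with $d+O(\sqrt d)$ constraints.
$(c)$~For LP-type problems of the same size and dimension,
$2^{O(d^{1/4}\log d)}$ operations suffice in expectation. Violator spaces are
therefore superpolynomially harder than LP-type problems.

\medskip\noindent
\textbf{Keywords:} LP-type Problem, Violator Space, Derandomization,
Lower Bound, Hypercube Partition

\section{Introduction}

\paragraph{The third stage.}
The LP-type problems of Sharir and Welzl \cite{SW} abstract linear
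programming, smallest enclosing balls and many other optimization problems,
including simple stochastic games \cite{Halman}. An algorithm for them sees
its input only through \emph{violation tests} and \emph{basis computations}.
Violator spaces \cite{GMRS} have the same primitives but no objective
function.

Clarkson's algorithm \cite{Clarkson} works in both frameworks. Its two
sampling stages, in the simplified form of Brise and G\"artner \cite{BG},
reduce a problem with $n$ constraints and combinatorial dimension $d$ to a few
problems with $O(d^2)$ constraints. These small problems go to a third stage,
which is responsible for all superpolynomial dependence on $d$. For LP-type
problems the third stage can be done in expected subexponential time, by the
methods of Kalai \cite{Kalai}, of Matou\v{s}ek, Sharir and Welzl \cite{MSW},
and of G\"artner \cite{Gaertner}. In particular, $e^{O(\sqrt n)}$ primitive
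operations suffice for $n$ constraints \cite{Gaertner}.

These methods use random choices, and their analysis uses the objective
function. It is natural to ask whether either can be dispensed with. The
deterministic algorithms of Chazelle and Matou\v{s}ek \cite{CM} and of Chan
\cite{Chan} need more than the primitives, and their dependence on $d$ is
$d^{O(d)}$. For violator spaces, Brise and G\"artner use brute force in the
third stage and ask whether the subexponential analysis can be extended.

\paragraph{Known lower bounds.}
Matou\v{s}ek \cite{Matousek} showed that the analysis in \cite{MSW} is nearly
tight for that particular algorithm. G\"artner \cite{Gaertner} proved an
exponential lower bound for all deterministic algorithms in the wider
framework of \emph{abstract optimization problems}. There the oracle may
answer with any better solution and need not respect the LP-type axioms, so
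the bound does not apply to LP-type problems. Acyclic unique sink orientations
of the $d$-cube do give LP-type problems, and for them Schurr and Szab\'o
\cite{SS} proved that deterministic algorithms need $\Omega(d^2/\log d)$
queries. Hansen and Zwick \cite{HZ26} recently listed improving this bound as
an open problem. We know of no stronger published bound for arbitrary
algorithms on LP-type problems or violator spaces.

\paragraph{The block adversary.}
Our main result is that randomness cannot be dispensed with: every
deterministic algorithm needs $\Omega((4/3)^{d/2})$ primitive operations on
LP-type problems with $4d/3$ constraints (Theorem~\ref{thm:det}). Brute force
needs $2^{O(d)}$ operations on such problems, and randomized algorithms need
only $e^{O(\sqrt d)}$. The bound stays exponential if the algorithm may solve
subproblems with $Cd$ constraints at unit cost, for any constant $C$. For
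subproblems with $r$ constraints it is $2^{\Omega(d^2/r)}$, and so it lasts
almost up to the size $O(d^2)$ of Clarkson's subproblems.

As in \cite{Gaertner}, the adversary declares whatever the algorithm looks at
to be worse than everything that is still undecided. The difficulty is to do
this exponentially often without ever creating a large basis. We split the
constraints into blocks and let each answer affect a single block. While that
block is being updated, a basis may contain all of it. But a basis needs only
a few constraints from each of the other blocks, and this keeps the dimension
down.

\paragraph{Hypercube partitions.}
Our second result is that the objective function matters too, even for
randomized algorithms. Write $k=n-d$. Nondegenerate violator spaces correspond
to partitions of the hypercube into subcubes \cite{BG}. We construct a random
partition on which every algorithm needs $n^{\Omega(k)}$ operations, as long
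as $2\le k\le n^{1/2-\varepsilon}$. Brute force is thus optimal in this range,
up to the constant in the exponent. For $k$ of order $\sqrt n$, the bound is
$2^{\Omega(\sqrt d)}$ (Corollary~\ref{cor:rand}). In contrast, Kalai's method
solves every LP-type problem with $n^{O(\sqrt k)}$ expected operations
(Theorem~\ref{thm:upper}). As far as we know, this is the first proof that
violator spaces are computationally harder than LP-type problems.

\paragraph{Applications.}
The bounds are unconditional, but they are about the abstract frameworks. They
say that a deterministic subexponential algorithm for a concrete LP-type
problem, such as simple stochastic games, has to use something beyond the
LP-type axioms. This can be possible: for linear programming, deterministic
strongly polynomial algorithms were announced in 2026 (see \cite{LTF}).

We answer the question of Brise and G\"artner only in part. The subexponential
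bound for LP-type problems in terms of $n-d$ is false for violator spaces. We
do not rule out a randomized algorithm for violator spaces that is
subexponential in $d$.

\section{Prerequisites}

\subsection{Violator Spaces and LP-type Problems}

Throughout, $H$ is a set of $n$ \emph{constraints}. We abbreviate
$G\cup\{h\}$ by $G+h$.

\begin{definition}[\cite{GMRS}]
A \emph{violator space} is a pair $(H,\Viol)$, where $\Viol\colon2^H\to2^H$
satisfies

\smallskip
\begin{tabular}{ll}
Consistency: & $G\cap\Viol(G)=\emptyset$ for all $G$;\\
Locality: & if $F\subseteq G$ and $G\cap\Viol(F)=\emptyset$, then
$\Viol(G)=\Viol(F)$.
\end{tabular}

\smallskip\noindent
A \emph{basis of $G$} is a minimal $B\subseteq G$ with $\Viol(B)=\Viol(G)$.
The \emph{dimension} $d$ is the largest size of a basis of any set. The space
is \emph{nondegenerate} if each set has only one basis. It is
\emph{basis-regular} if all bases of sets of size at least $d$ have size
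exactly $d$. To \emph{solve} it means to find a basis of $H$.
\end{definition}

\begin{definition}[\cite{SW}]
Let $w\colon 2^H\to\mathbb{R}$, and put
$\Viol(G)=\{h\in H\mid w(G+h)>w(G)\}$. The pair $(H,w)$ is an \emph{LP-type
problem} if for all $F\subseteq G$ we have $w(F)\le w(G)$, and if $w(F)=w(G)$
implies $\Viol(F)=\Viol(G)$.
\end{definition}

For an LP-type problem, $(H,\Viol)$ is a violator space, and for
$F\subseteq G$ we have $\Viol(F)=\Viol(G)$ if and only if $w(F)=w(G)$
\cite{GMRS}. So a basis of $G$ is a minimal subset of $G$ with value $w(G)$.

\subsection{Queries}

\begin{definition}
An \emph{$r$-query} is a set $G\subseteq H$ with $|G|\le r$. Its answer
consists of the whole set $\Viol(G)$, a basis of $G$ (say the
lexicographically first), and, for an LP-type problem, the value $w(G)$.
\end{definition}

The algorithm knows $H$ and $d$, and we count only its queries. The standard
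primitives take a basis $B$ and a constraint $h$. The violation test decides
whether $h\in\Viol(B)$, and the basis computation returns a basis of $B+h$.
One $(d+1)$-query does either job, so lower bounds for $(d+1)$-queries are
lower bounds for primitive operations.

For $d\le r\le n$, \emph{brute force} solves every violator space with
$\binom nr$ queries: some $r$-element set contains a basis of $H$, such a set
has no violators, and a basis of a set without violators is a basis of $H$.

\section{Deterministic Algorithms}

The adversary builds its problem from the bottom up, starting with the sets of
smallest value. We first describe a representation that allows this.

\subsection{Lists of Cuts}

A \emph{list} is a sequence $C_1,C_2,\dots$ of subsets of $H$, which we call
\emph{cuts}. A \emph{transversal} of a list is a subset of $H$ that meets all
its cuts. The next lemma restates the concrete LP-type problems of \cite{GMRS}
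in this language.

\begin{lemma}\label{lem:list}
Let $C_1,\dots,C_N$ be a list with $C_N=\emptyset$, and define
\[
  w(G):=\min\{i\mid G\cap C_i=\emptyset\}.
\]
Then $(H,w)$ is an LP-type problem with $\Viol(G)=C_{w(G)}$. The bases of $G$
are the minimal transversals of $C_1,\dots,C_{w(G)-1}$ that are contained
in~$G$.
\end{lemma}

\begin{proof}
A superset of $G$ meets every cut that $G$ meets, so $w$ is monotone. The set
$G+h$ meets all cuts before $C_{w(G)}$, so $w(G+h)>w(G)$ holds exactly if
$h\in C_{w(G)}$. Hence $\Viol(G)=C_{w(G)}$, which depends only on $w(G)$.
Finally, every subset of $G$ misses $C_{w(G)}$. Such a subset therefore has
value $w(G)$ exactly if it meets all earlier cuts.
\end{proof}

Two consequences will be used. First, as soon as a list contains a cut that
$G$ misses, the answer to the query $G$ is fixed, however the list is
continued. Second, the dimension is at most $d$ if the list is thin in the
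following sense.

\begin{definition}
A list is \emph{thin} if every minimal transversal of each of its prefixes has
at most $d$ elements.
\end{definition}

\subsection{The Block Adversary}

Fix integers $M,m,d,r\ge1$ and $s\ge0$ with
\begin{equation}\label{eq:param}
  s\le m \qquad\text{and}\qquad m+(M-1)s\;\le\; d\;\le\; r\;\le\; n:=Mm .
\end{equation}
Partition $H$ into \emph{blocks} $X_1,\dots,X_M$ of size $m$. For each block,
the adversary keeps a family $\A_i$ of candidates for the part of the solution
that lies in $X_i$. A query of size at most $r$ has at most $r/M$ elements in
some block. The adversary discards the candidates of that block which the
query contains, and it appends cuts to its list that record this decision.

\begin{definition}
A \emph{candidate family} for block $i$ is a nonempty family of subsets of
$X_i$, each of size at most $s$. A list \emph{represents} the candidate
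families $\A_1,\dots,\A_M$ if its transversals are exactly the sets $G$ with
$|G|\ge d$ that contain a member of every $\A_i$.
\end{definition}

Let $\A'$ be a candidate family for block $i$ in which every member contains a
member of $\A_i$. The operation $\Restrict(i,\A')$ replaces $\A_i$ by $\A'$.
It also appends to the list, in any order, all subsets of $X_i$ that meet
every member of $\A'$.

\begin{algorithm}[H]
start with the list of all $(n-d+1)$-element subsets of $H$\;
$\A_i\leftarrow\{\emptyset\}$ for all $i$\;
\lFor{$i=1,\dots,M$}{$\Restrict\big(i,\binom{X_i}{s}\big)$}
\ForEach{query $G$}{
  choose $i$ with $|G\cap X_i|\le r/M$\;
  $\Restrict(i,\{A\in\A_i\mid A\not\subseteq G\})$\;
  answer the query from the list\;
}
\caption{The block adversary}
\end{algorithm}

The transversals of the initial list are the sets with at least $d$ elements.
So this list represents $\{\emptyset\},\dots,\{\emptyset\}$. It is thin,
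because every $d$-element set is a transversal of every prefix. The key step
is that both properties survive a restriction, however many cuts it appends.

\begin{lemma}\label{lem:restrict}
If the list is thin and represents $\A_1,\dots,\A_M$ before a call of
$\Restrict(i,\A')$, then it is thin and represents the updated families
afterwards.
\end{lemma}

\begin{proof}
If $G$ contains a member of $\A'$, it meets all new cuts. If it does not, then
$X_i\setminus G$ meets every member of $\A'$ and is a new cut that $G$ misses.
Since every member of $\A'$ contains a member of the old family $\A_i$, the
new list represents the updated families.

For thinness, consider a prefix that ends among the new cuts, and let $G$ be a
transversal of it. Then $G$ is a transversal of the old list. Hence
$|G|\ge d$, and $G$ contains some $A_j\in\A_j$ for each $j$. By
\eqref{eq:param}, the set
\[
  (G\cap X_i)\;\cup\;\bigcup_{j\ne i}A_j
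\]
has at most $m+(M-1)s\le d$ elements. Enlarge it to a set $G'\subseteq G$ with
exactly $d$ elements. Then $G'$ contains $A_1,\dots,A_M$, so it meets all old
cuts. Moreover $G'\cap X_i=G\cap X_i$, and the new cuts lie in $X_i$. So $G'$
meets every new cut that $G$ meets, and it is a transversal of the prefix.
Hence no minimal transversal has more than $d$ elements.
\end{proof}

As long as no family becomes empty, the adversary can therefore continue.
After it has processed a query $G$, the set $G$ is no longer a transversal, so
the answer can indeed be read from the list. It remains to finish the list.

\begin{lemma}\label{lem:finish}
Suppose that the adversary has processed some queries and that no family has
become empty. Then there is an LP-type problem that agrees with all answers
given, and in which every queried set has value less than $w(H)$. This problem
has dimension exactly $d$, it is basis-regular, and $H$ has a unique basis.
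\end{lemma}

\begin{proof}
Choose $A_i\in\A_i$ and call $\Restrict(i,\{A_i\})$ for each $i$. The union of
the $A_i$ has $Ms\le d$ elements. Enlarge it to a set $B^*$ with $d$ elements,
and append the cuts $\{h\}$ for $h\in B^*$. At each of these steps, the
transversals are the sets of size at least $d$ that contain a certain subset
of $B^*$. So the list stays thin, and in the end $B^*$ is its only minimal
transversal. Now append $C_N=\emptyset$ and apply Lemma~\ref{lem:list}.

We have $w(H)=N$, and $B^*$ is the only basis of $H$. Together with thinness,
this shows that the dimension is exactly $d$. Every queried set misses an
earlier cut, so it has received the correct answer and has value less than
$N$. A set of size at least $d$ meets all cuts of the initial list. Its bases
then do so as well, and so they have size at least $d$. This is
basis-regularity.
\end{proof}

\begin{lemma}\label{lem:count}
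Assume \eqref{eq:param}. Every deterministic algorithm that solves all LP-type
problems of the kind in Lemma~\ref{lem:finish} with $r$-queries makes, in the
worst case, at least $Q$ queries, where
\[
  Q+1=\binom ms\Big/\binom{\lfloor r/M\rfloor}{s}\;\ge\;\Big(\frac nr\Big)^{s}.
\]
\end{lemma}

\begin{proof}
Each family starts with $\binom ms$ members, and one query removes at most
$\binom{\lfloor r/M\rfloor}{s}$ of them. So the adversary can process any
number of queries that is less than $Q+1$ without emptying a family.

Suppose that the algorithm always stops after at most $q<Q$ queries, and run
it against the adversary. By Lemma~\ref{lem:finish}, the answers are at all
times those of a legal input. So the algorithm stops after at most $q$ queries
and outputs a set $B$ of size $d\le r$. Let the adversary process $B$ as one
more query. Lemma~\ref{lem:finish} now gives a problem on which the algorithm
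outputs $B$ although $w(B)<w(H)$, a contradiction.

The inequality follows from $\binom as/\binom ms\le(a/m)^s$ for $a\le m$.
\end{proof}

\begin{theorem}\label{thm:det}
Consider deterministic algorithms for LP-type problems of dimension $d$.
\begin{enumerate}
\item[\rm(i)] If $d$ is divisible by $3$, every algorithm needs
$\Omega((4/3)^{d/2})$ queries of size $d+1$ on problems with $4d/3$
constraints.
\item[\rm(ii)] For every $d\ge1$ and $r\ge d$, every algorithm needs at least
$2^{\lfloor d^2/(8r)\rfloor}-1$ queries of size $r$ on problems with at most
$3r$ constraints.
\end{enumerate}
Both bounds hold for basis-regular problems in which $H$ has a unique basis.
\end{theorem}

\begin{proof}
For (i), take $M=2$, $s=d/3$, $m=2s$ and $r=d+1$ in Lemma~\ref{lem:count}. By
Stirling's formula,
\[
  \binom{2s}{s}\Big/\binom{\lfloor(3s+1)/2\rfloor}{s}
  =\Theta\bigg(\frac{4^s}{(27/4)^{s/2}}\bigg)
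  =\Theta\big((4/3)^{3s/2}\big).
\]
For (ii), take $m=\lceil d/2\rceil$, $M=\lceil 2r/m\rceil$ and
$s=\lfloor d^2/(8r)\rfloor$. Then $s\le m$ and $2r\le n\le 3r$. The integer
$(M-1)s$ is at most $(2r/m)\cdot d^2/(8r)\le d/2$, so \eqref{eq:param} holds.
Lemma~\ref{lem:count} gives $Q+1\ge2^s$.
\end{proof}

Part (ii) shows that no deterministic procedure can reduce an LP-type problem
to polynomially many subproblems of size $o(d^2/\log d)$. The theorem also
bounds the amount of randomness that a subexponential algorithm needs.

\begin{corollary}
An algorithm that always solves LP-type problems with $4d/3$ constraints
correctly, and makes an expected number of $2^{o(d)}$ queries of size $d+1$,
uses $\Omega(d)$ random bits in the worst case.
\end{corollary}

\begin{proof}
Suppose it uses at most $\rho$ bits and at most $q$ queries in expectation.
Run it for all $2^\rho$ bit strings in parallel until one run stops. This is a
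deterministic algorithm with at most $2^\rho q$ queries, and
Theorem~\ref{thm:det}(i) applies.
\end{proof}

\section{Hypercube Partitions}

We now turn to randomized algorithms. Here $d=n-k$, and it is convenient to
describe a set $G$ by the set $R=H\setminus G$ of constraints that it omits.
We will partition $2^H$ into intervals
$[P,U]=\{R\mid P\subseteq R\subseteq U\}$ with $|U|\ge k$. Such partitions
also occur in the study of Stanley depth \cite{BHKTY}. Solving the violator
space will mean finding the interval that contains $\emptyset$, by asking only
about sets $R$ of size close to $k$.

\subsection{A Random Partition}

Let $n\ge4k^2$ and $m=\lfloor n/(2k)\rfloor$, so that
\[
  \lambda:=2k/m\le1 .
\]
Partition $H$ into \emph{layers} $L_1,\dots,L_{2k}$ of size at least $m$, and
let $\supp(R)=\{i\mid R\cap L_i\neq\emptyset\}$.

Fix an injective map $\sigma$ that sends each $I\subseteq\{1,\dots,2k\}$ with
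$|I|<k$ to a superset with one more element. It exists by Hall's theorem: for
$i<k$, the inclusion graph between $i$-sets and $(i+1)$-sets is biregular with
degrees $2k-i\ge i+1$. For $P\subseteq H$ with $|P|<k$, let $L(P)$ be the
layer whose index $\sigma$ adds to $\supp(P)$. Note that $P\cap L(P)=\emptyset$.
The \emph{children} of $P$ are the sets
\[
  P\cup A,\qquad \emptyset\ne A\subseteq L(P).
\]
Sets of size at least $k$ have no children.

\begin{lemma}\label{lem:forest}
Every subset of $H$ is a child of at most one set.
\end{lemma}

\begin{proof}
If $R$ is a child of $P$, then $\supp(R)=\sigma(\supp(P))$. As $\sigma$ is
injective, $R$ determines $\supp(P)$. Hence it determines $L(P)$ and
$P=R\setminus L(P)$.
\end{proof}

So we have a rooted forest on $2^H$, and $\emptyset$ is one of its roots. Let
$T(P)$ consist of $P$ and its descendants. The forest is known to the
algorithm; the randomness comes next.

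For each $P$ with $|P|<k$, independently, choose a \emph{secret} $S(P)$
uniformly among the $(k-|P|)$-element subsets of $L(P)$. For $|P|\ge k$ put
$S(P)=\emptyset$. The edge from $P$ to its child $P\cup A$ is \emph{open} if
$A\subseteq S(P)$. By induction on the size, we call a set a \emph{follower}
if it has a parent, the parent is a leader, and the edge between them is open.
All other sets are \emph{leaders}. This is the rule for won and lost positions
in a game tree: a set is a leader exactly if the maximal open path from it
towards the root has even length.

The interval $[P,P\cup S(P)]$ of a leader $P$ consists of $P$ and the
followers whose parent is $P$. By Lemma~\ref{lem:forest}, these intervals
partition $2^H$. Define $\Viol(G)$ as the leader of the interval that contains
$H\setminus G$. The following is an instance of the correspondence in
\cite{BG}.

\begin{lemma}\label{lem:space}
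$(H,\Viol)$ is a nondegenerate violator space of dimension $n-k$. If
$\Viol(G)=P$, then the basis of $G$ is $H\setminus(P\cup S(P))$.
\end{lemma}

\begin{proof}
Consistency holds since $\Viol(G)\subseteq H\setminus G$. If $F\subseteq G$
and $G$ misses $P=\Viol(F)$, then
$P\subseteq H\setminus G\subseteq H\setminus F$. So $H\setminus G$ lies in the
same interval as $H\setminus F$, which is locality. The sets with violator set
$P$ are the complements of the members of $[P,P\cup S(P)]$, and all of them
contain $H\setminus(P\cup S(P))$. This set has at most $n-k$ elements, with
equality for the leader $P=\emptyset$.
\end{proof}

\subsection{The Lower Bound}

Fix $j$ with $1\le j\le k$. In this subsection we identify an $(n-j)$-query
with its complement. A query is thus a set $R$ with $|R|\ge j$, and its answer
is the leader of its interval together with that leader's secret.

We say that $R$ \emph{hits} $P$ if $R\in T(P)$ and all edges on the path from
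$P$ to $R$ are open. A run of an algorithm hits $P$ if one of its queries
does. Let $N_P$ be the number of queries in $T(P)$ up to and including the
first one that hits $P$, or the number of all queries in $T(P)$ if there is no
hit. We may assume that no query is repeated, so that all runs are finite.

\begin{lemma}\label{lem:hit}
Let $P\subseteq H$. Fix the secrets of all sets outside $T(P)$, and choose the
others at random. Then, for every deterministic algorithm,
\[
  \Pr[\text{\rm the run hits }P]\;\le\;\lambda^{\,j-|P|}\;\Exp[N_P].
\]
\end{lemma}

We first draw the consequences and then prove the lemma.

\begin{theorem}\label{thm:rand}
Let $n\ge4k^2$ and $1\le j\le k$. Suppose that a randomized algorithm solves
every nondegenerate violator space with $n$ constraints and dimension $n-k$
with probability at least $1/2$, using an expected number of at most $Q$
queries of size at most $n-j$. Then
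\[
  Q+1\;\ge\;\frac12\left(\frac{\lfloor n/(2k)\rfloor}{2k}\right)^{j}.
\]
\end{theorem}

\begin{proof}
Run the algorithm on the random space above. If its output has size $n-k$, let
it submit the output as a last query. The correct output is the complement of
$S(\emptyset)$, and $S(\emptyset)$ hits $\emptyset$. Apply Lemma~\ref{lem:hit}
with $P=\emptyset$ and average over the coins of the algorithm. This gives
$1/2\le\lambda^j(Q+1)$.
\end{proof}

\begin{corollary}\label{cor:rand}
For randomized algorithms with $(d+1)$-queries, the expected number of queries
needed on nondegenerate violator spaces with $n=d+k$ constraints is
\begin{enumerate}
\item[\rm(i)] at least $2^{k-2}-1=2^{\Omega(\sqrt d)}$, if
$k=\lfloor\sqrt{d/8}\rfloor\ge2$;
\item[\rm(ii)] $n^{\Theta(k)}$, if $2\le k\le n^{1/2-\varepsilon}$ for a fixed
$\varepsilon>0$;
\item[\rm(iii)] $\Theta(n^{k-1})$, if $k\ge2$ is fixed.
\end{enumerate}
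\end{corollary}

\begin{proof}
Take $j=k-1$ in Theorem~\ref{thm:rand}. In (i) we have $n\ge8k^2$, so
$\lambda\le1/2$. In (ii) we have $\lambda\le 8n^{-2\varepsilon}$ for large
$n$, and in (iii) $\lambda=O(1/n)$. For the upper bounds, brute force makes
$\binom n{k-1}$ queries.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:hit}]
We use downward induction on $|P|$. If $|P|\ge j$, the claim holds because
$\lambda\le1$ and a hit implies $N_P\ge1$. So let $|P|<j$. Then $P$ cannot be
queried, and a query hits $P$ exactly if it hits a child $P\cup A$ with
$A\subseteq S(P)$. Each query hits at most one child of $P$. Let the
\emph{stopped run} be the run of the algorithm up to and including its first
hit of $P$. It has $N_P$ queries in $T(P)$.

\medskip\noindent\textbf{Step 1: a run that does not depend on $S(P)$.}
Condition on all secrets except $S(P)$. Let the \emph{blind run} be the run
against the oracle that applies the same rules with $S(P)$ replaced by
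$\emptyset$. (If the algorithm has no instruction for some answer, it stops.)

A query $R$ that does not hit $P$ in the true instance gets the same answer
from both oracles. Indeed, the maximal open path from $R$ towards the root
does not contain $P$, so it is the same for both oracles. This path determines
the leader of the interval of $R$. That leader lies on the path, so its secret
is not $S(P)$. It follows that the stopped run is an initial part of the blind
run.

\medskip\noindent\textbf{Step 2: from $P$ to its children.}
Let $P\cup A_1,\dots,P\cup A_\ell$ be the children of $P$ that the blind run
hits, in the order in which they are first hit. This sequence does not depend
on $S(P)$. Put
\[
  x_i:=\Pr[A_i\subseteq S(P)]\le(k/m)^{|A_i|},\qquad y_i:=x_1+\dots+x_i .
\]
The true run hits $P$ only if some $A_i$ is contained in $S(P)$, which has
probability at most $z:=\min(1,y_\ell)$. On the other hand, if none of
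$A_1,\dots,A_{i-1}$ is contained in $S(P)$, then the stopped run lasts long
enough to hit $P\cup A_i$. This has probability at least $\max(0,1-y_{i-1})$.
Now
\[
  \sum_{i=1}^\ell x_i\max(0,1-y_{i-1})\;\ge\;\int_0^{z}(1-t)\,dt\;\ge\;\frac z2,
\]
and $2x_i\le\lambda^{|A_i|}$ because $A_i\ne\emptyset$. Therefore
\begin{equation}\label{eq:children}
  \Pr[\text{the run hits }P]\;\le\;
  \sum_{\emptyset\ne A\subseteq L(P)}\lambda^{|A|}\,
  \Pr[\text{the stopped run hits }P\cup A].
\end{equation}
By averaging, \eqref{eq:children} also holds without the conditioning.

\medskip\noindent\textbf{Step 3: the induction hypothesis.}
Consider a child $W=P\cup A$, and let $N'_W$ be the number of queries of the
stopped run in $T(W)$. Condition on all secrets outside $T(W)$. They determine
which queries outside $T(W)$ hit $P$. So we can modify the algorithm to halt
after the first such query. A query in $T(W)$ that hits $P$ also hits $W$.
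Hence the modified run and the stopped run coincide up to and including their
first hit of $W$, and they coincide entirely if there is no such hit. Applying
the induction hypothesis to the modified algorithm and averaging, we get
\[
  \Pr[\text{the stopped run hits }W]\;\le\;\lambda^{\,j-|P|-|A|}\;\Exp[N'_W].
\]
We substitute this into \eqref{eq:children}. The trees $T(W)$ are disjoint
subsets of $T(P)$, so $\sum_W N'_W\le N_P$, and the lemma follows.
\end{proof}

\subsection{Comparison with LP-type Problems}

To complete the separation, we need an upper bound for LP-type problems in
terms of $k$. The method is not new: it is Kalai's idea \cite{Kalai} of first
collecting many usable facets and then choosing one at random, organized with
interrupted recursive calls as in \cite{HZ15,HZ26}. Those papers give sharper
bounds for linear programs and for cubes. We include a short proof that covers
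arbitrary, possibly degenerate, LP-type problems.

Let $(H,w)$ have dimension $d=n-k$ with $k\ge1$ and $n\ge2$. Put
$u(R):=w(H\setminus R)$, so that $u$ does not increase when $R$ grows. Call
the $k$-element subsets of $H$ \emph{corners}. A corner $R\supseteq F$ is
\emph{optimal for $F$} if $u(R)=u(F)$.

\begin{lemma}\label{lem:pivot}
Given a corner $R\supseteq F$, two $(d+1)$-queries either show that $R$ is
optimal for $F$ or yield a corner $R'\supseteq F$ with $u(R')>u(R)$.
\end{lemma}

\begin{proof}
Query $G=H\setminus R$. If $\Viol(G)\subseteq F$, then locality gives
$w(H\setminus F)=w(G)$. Otherwise take $h\in\Viol(G)\setminus F$ and query
$G+h$. Enlarge its basis to a $d$-element set $G'\subseteq G+h$, and let
$R'=H\setminus G'$.
\end{proof}

We call this operation a \emph{pivot}. Fix $0<\eta\le1/4$, and for an integer
$t\ge0$ write $t'=\lfloor(1-\eta)t\rfloor$. The procedure $\Search(F,R,t)$
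below looks for a corner that is optimal for $F$. It \emph{visits} the corner
$R$ and all corners produced by pivots in it or in its subcalls. It is
\emph{interrupted}, together with its running subcalls, as soon as the visited
corners cover more than $t$ elements outside $F$.

\begin{algorithm}[H]
\lIf{$R=F$}{\Return $R$}
\Repeat{the pivot reports that $R$ is optimal for $F$}{
  call $\Search(F,R,t')$; if it is not interrupted, \Return its result\;
  $Y\leftarrow$ the elements outside $F$ covered during that call\;
  choose $b\in Y$ uniformly at random, and a corner $R_b\ni b$ visited by
  that call\;
  $R\leftarrow\Search(F+b,R_b,t)$\;
  pivot for $F$, replacing $R$ by the better corner if there is one\;
}
\Return $R$
\caption{$\Search(F,R,t)$}
\end{algorithm}

If the second subcall is interrupted, then so is its caller. By induction,
every corner visited by a call contains $F$ and has value at least that of the
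starting corner, and a call that is not interrupted returns a corner that is
optimal for $F$.

\begin{theorem}\label{thm:upper}
Every LP-type problem with $n$ constraints and dimension $d=n-k$ can be solved
with an expected number of $n^{O(\sqrt k)}$ queries of size at most $d+1$.
\end{theorem}

\begin{proof}
The call $\Search(\emptyset,R,n)$ is never interrupted. It returns a corner
whose complement has value $w(H)$, and one more query gives a basis of $H$.
Let $\tau(i,t)-1$ be the largest expected number of pivots in a call with
$|F|=k-i$ and bound $t$. We have $\tau(0,t)=\tau(i,0)=1$. Let $i,t\ge1$.

Call the choice of $b$ \emph{good} if at least $t-t'$ elements $b'\in Y$
satisfy $u(F+b')\le u(F+b)$. Since $|Y|\ge t'+1$, the probability that the
choice is not good is at most
\[
  \frac{t-t'-1}{t'+1}\;\le\;\frac{\eta}{1-\eta}.
\]
Suppose that the choice is good and the loop continues. All corners visited
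from then on have value larger than $u(F+b)$, so they contain none of these
elements $b'$. In the next round, the first subcall either returns an optimal
corner or covers more than $t'$ other elements. In the latter case more than
$t$ elements have been covered in total, and the call is interrupted. So a
good choice is the last one, and the expected number of choices is at most
$(1-\eta)/(1-2\eta)\le1+2\eta$. The first subcall is made at most once more
than there are choices. Hence
\[
  \tau(i,t)\;\le\;(1+2\eta)\,\tau(i-1,t)+3\,\tau(i,t').
\]
Let $\ell(t)$ be the number of steps $t\mapsto t'$ needed to reach $0$. Since
$\frac{1+2\eta}{1+3\eta}+\frac\eta2\le1$, induction gives
\[
  \tau(i,t)\;\le\;(1+3\eta)^i\,(6/\eta)^{\ell(t)} .
\]
Finally $\ell(n)\le1+(\ln n)/\eta$. With $\eta=\min(1/4,(\ln n)/\sqrt k)$ we
obtain $\ln\tau(k,n)=O(\sqrt k\,\ln n)$.
\end{proof}

\begin{corollary}
Let $n=d+\lfloor\sqrt{d/8}\rfloor$. For randomized algorithms with
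$(d+1)$-queries, LP-type problems with $n$ constraints and dimension $d$ can
be solved with $2^{O(d^{1/4}\log d)}$ expected queries, while violator spaces
with the same parameters require $2^{\Omega(\sqrt d)}$.
\end{corollary}

\begin{proof}
Combine Theorem~\ref{thm:upper} with Corollary~\ref{cor:rand}(i).
\end{proof}

\section{Conclusion}

The subexponential algorithms for LP-type problems rely on random choices and
on an objective function, and we have shown that each of the two is worth a
superpolynomial factor. Without random choices, the third stage of Clarkson's
algorithm takes exponential time in the dimension. Without an objective
function, brute force is essentially optimal for
$n-d\le n^{1/2-\varepsilon}$.

Two questions remain open. The first is whether randomized algorithms can
solve violator spaces in time subexponential in $d$. Our partition uses $2k$
layers of size at least $2k$, so it cannot give more than $2^{O(\sqrt d)}$.
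The second is whether Theorem~\ref{thm:det} holds for nondegenerate problems,
or even for unique sink orientations of cubes. In the problems built by the
block adversary, proper subsets of $H$ can have many bases, and removing
degeneracy may increase the dimension \cite{MS}.

\end{document}
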